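\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper,textwidth=6.5in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\point}{point}
\DeclareMathOperator{\lin}{line}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}} \def\N{\mathbb{N}}

\title{Linear Inequalities for Ehrhart Polynomials Are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Betke and McMullen asked which linear inequalities hold for the coefficients
of the Ehrhart polynomials of all lattice $d$-polytopes. We prove that these
inequalities cannot be listed: as $d$ varies, they do not form a recursively
enumerable set. In particular, no algorithm decides whether a given linear
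inequality is valid, and if ZFC is consistent, then some valid inequalities
cannot be proved in it. The main step is a transfer theorem which turns linear
inequalities for the Hilbert functions of graded cones, such as sumset
inequalities, into linear inequalities for Ehrhart coefficients. We combine it
with an encoding of Hilbert's tenth problem by sumsets.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^d$ be a \emph{lattice $d$-polytope}, that is, a
$d$-dimensional convex polytope with vertices in $\Z^d$. By a theorem of
Ehrhart \cite{ehrhart}, the number $i_P(n)$ of lattice points in $nP$ is a
polynomial in $n$. We write it in two ways,
\[
  i_P(n)\ =\ \sum_{i=0}^d c_i\,n^i\ =\ \sum_{i=0}^d a_i\binom{n+d-i}{d}.
\]
The vector $(a_0,\dots,a_d)$ is the \emph{$h^*$-vector} of $P$. We have $a_0=1$,
and $a_0+\dots+a_d$ is the normalized volume of $P$. Linear inequalities for
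the $c_i$ and for the $a_i$ are the same thing, and we work with the latter.
A \emph{linear inequality} consists of a dimension $d$ and integers
$\alpha_0,\dots,\alpha_d$. It is \emph{valid} if
\[
  \alpha_0a_0+\alpha_1a_1+\dots+\alpha_da_d\ \ge\ 0
  \qquad\text{for every lattice $d$-polytope.}
\]

Scott \cite{scott} described the Ehrhart polynomials of polygons. In general
dimension, Stanley \cite{stanley80} proved that $a_i\ge0$. Betke and McMullen
\cite{BM} deduced inequalities for the $c_i$ and asked for others, and more
were found by Stanley \cite{stanley91} and Hibi \cite{hibi}. Some of them
depend on the \emph{degree} $s=\max\{i:a_i\ne0\}$. Beck, De Loera, Develin,
Pfeifle, and Stanley \cite[Section 3]{BDDPS} added a further family, assembled
the known inequalities into a polyhedral complex with one cell for each $s$,
and posed the problem of finding the missing ones. Stapledon \cite{stapledon}
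then brought in additive number theory and obtained infinitely many new
families. He also determined the balanced inequalities for polytopes with an
interior lattice point in low dimensions. Later work includes
\cite{BH,HKN,LTTZ,tsuchiya}, and \cite{FH} is a survey.

Our main result is that this search cannot be completed.

\begin{theorem}\label{thm:main}
The set of valid linear inequalities for the coefficients of Ehrhart
polynomials is not recursively enumerable.
\end{theorem}

Thus every algorithm that prints only valid inequalities misses some. This
remains true if we close its output under nonnegative rational combinations.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[\upshape(a)] No algorithm decides whether a linear inequality is valid.
The same holds for validity on the polytopes of a given dimension $d$ and
degree $s$.
\item[\upshape(b)] If ZFC is consistent, then there is a valid linear inequality
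whose validity cannot be proved in ZFC.
\item[\upshape(c)] The volume of the smallest counterexample to an invalid
inequality is not bounded by any computable function of the inequality.
\end{enumerate}
\end{corollary}

The dimension is part of the input in these statements. We do not prove
undecidability in a fixed dimension.

The proof passes through a larger class of counting functions. A \emph{graded
cone} consists of a lattice $\Lambda$, a full-dimensional rational polyhedral
cone $\Gamma\subset\Lambda\otimes\R$, and a homomorphism $\delta:\Lambda\to\Z$
whose linear extension is positive on $\Gamma\setminus\{0\}$. Its \emph{Hilbert
function} is
\[
  H(i)\ =\ \#\{x\in\Gamma\cap\Lambda:\ \delta(x)=i\}.
\]
We say that the cone has \emph{type $(r,J)$} if it has dimension $r$, the map
$\delta$ is onto, and $\Gamma$ is the nonnegative real span of lattice points of
degree at most $J$. We consider expressions
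\begin{equation}\label{eq:Psi}
  \Psi(H)\ =\ \psi_0+\psi_1H(1)+\dots+\psi_JH(J),\qquad\psi_i\in\Z.
\end{equation}
Our second result, proved in Section \ref{sec:cones}, encodes arithmetic in
such expressions.

\begin{theorem}\label{thm:cones}
From a system of Diophantine equations one can compute positive integers $r,J$
and an expression \eqref{eq:Psi} with the following properties.
\begin{enumerate}
\item[\upshape(a)] If the system has no integer solution, then $\Psi(H)\ge0$ for
every graded cone.
\item[\upshape(b)] If it has one, then $\Psi(H)=-1$ for some graded cone of type
$(r,J)$.
\end{enumerate}
\end{theorem}

Our third result carries inequalities from graded cones to lattice polytopes.
Its proof occupies Sections \ref{sec:family}--\ref{sec:last}.

\begin{theorem}\label{thm:transfer}
From positive integers $r,J$ and an expression \eqref{eq:Psi} one can compute
an infinite sequence of linear inequalities for Ehrhart coefficients with the
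following properties.
\begin{enumerate}
\item[\upshape(a)] If $\Psi(H)\ge0$ for every graded cone, then at least one of
them is valid.
\item[\upshape(b)] If $\Psi(H)<0$ for some graded cone of type $(r,J)$, then none
of them is valid.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is an analogue of the theorem of Hatami and Norine
\cite{HN} on linear inequalities between graph homomorphism densities.
Obstructions to describing $f$-vectors of polytopes were studied in
\cite{SZ,nevo}. The encoding of equations by point configurations goes back to
von Staudt, and Sturmfels \cite{sturmfels} applied it to decision problems for
polytopes. The use of Kneser-type theorems for $h^*$-vectors is due to
Stapledon \cite{stapledon}. Our Lemma \ref{lem:gap} is a quantitative relative of
the theorem of Hofscheier, Katth\"an, and Nill \cite{HKN} that the
$h^*$-vector of a spanning polytope has no gaps.

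\section{An appetizer: sums of lattice points}

A graded cone is closed under addition, and this alone gives inequalities
whose cases of equality carry geometric information. Put
\[
  \point(i)=H(3i)-2H(i)+1,\qquad \lin(i)=H(2i)-2H(i)+1.
\]

\begin{lemma}\label{lem:tests}
For every graded cone and every $i\ge1$, the numbers $\point(i)$ and $\lin(i)$
are nonnegative. If $\point(i)=0$, then the cone has exactly one lattice point
of degree $i$. If $\lin(i)=0$, then its lattice points of degree $i$ are
collinear.
\end{lemma}

\begin{proof}
Both numbers are positive if $H(i)=0$. Otherwise, order the lattice points
$x_1,\dots,x_m$ of degree $i$ by a generic linear form. Raising one summand at a
time gives $k(m-1)+1$ distinct sums of $k$ of these points. Hence
$\point(i)\ge m-1$ and $\lin(i)\ge0$. If $\lin(i)=0$, then the only points of
degree $2i$ are the $2x_j$ and the $x_j+x_{j+1}$. This forces
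$x_{j-1}+x_{j+1}=2x_j$ for $1<j<m$.
\end{proof}

Nothing of this kind holds for the $a_i$ directly. For $1\le k\le(d+1)/2$ there are
$d$-simplices with $\sum a_it^i=1+qt^k$ and $q$ arbitrarily large
\cite[Section 2]{FH}. So a valid inequality has $\alpha_k\ge0$ for all these
$k$. To get around this we will construct a valid inequality $\Phi\ge0$ such
that $\Phi$ is at least a fixed fraction of the volume, unless the polytope has
a special structure. For polytopes with this structure, certain coefficients
$a_i$ are the values of the Hilbert function of a graded cone, up to an error
controlled by $\Phi$.

\section{Linear inequalities for graded cones}\label{sec:cones}

In this section we prove Theorem \ref{thm:cones}. After introducing new
variables, we may assume that each equation has one of the forms
\[
  x_i=1,\qquad x_i+x_j=x_k,\qquad x_ix_j=x_k.
\]
We first translate the system into conditions on lattice points $q_a$, indexed
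by finitely many \emph{labels} $a$. We write $a=b$ for the condition $q_a=q_b$,
and $ab\parallel a'b'$ for the condition that $q_a-q_b$ and $q_{a'}-q_{b'}$ are
linearly dependent.

Take labels $O,A,B$, two labels $X_i,Y_i$ for each variable, and a label $Z$ for
each equation of the second form. Impose
\begin{center}
\begin{tabular}{ll}
$OX_i\parallel OA$,\quad $OY_i\parallel OB$,\quad $X_iY_i\parallel AB$
 & for each variable $x_i$,\\
$X_i=A$ & for $x_i=1$,\\
$X_iZ\parallel OB$,\quad $Y_jZ\parallel OA$,\quad $ZX_k\parallel AB$
 & for $x_i+x_j=x_k$,\\
$AY_j\parallel X_iY_k$ & for $x_ix_j=x_k$.
\end{tabular}
\end{center}
By adding copies of labels, tied to the originals by conditions $a=b$, we
arrange that the four labels in each condition $ab\parallel a'b'$ are distinct.

\begin{lemma}\label{lem:staudt}
If the system has an integer solution, then the conditions hold for a
configuration in $\Z^2$ with $q_O=0$, $q_A=(1,0)$, and $q_B=(0,1)$. Conversely,
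suppose that they hold for a configuration in some lattice, that $e_1=q_A-q_O$
and $e_2=q_B-q_O$ are linearly independent, and that $e_1$ is primitive. Then the
system has an integer solution.
\end{lemma}

\begin{proof}
For the first claim, place $X_i$ at $(x_i,0)$, $Y_i$ at $(0,x_i)$, and $Z$ at
$(x_i,x_j)$. For the second, translate so that $q_O=0$. The first line of
conditions gives $q_{X_i}=x_ie_1$ and $q_{Y_i}=x_ie_2$, and $x_i\in\Z$ because
$e_1$ is primitive. The third line gives $q_Z=x_ie_1+x_je_2$ and then
$x_k=x_i+x_j$. The fourth says that $(1,-x_j)$ and $(x_i,-x_k)$ are dependent,
that is, $x_k=x_ix_j$.
\end{proof}

Next we define a connected bipartite graph, whose vertices we call rows and
columns. The columns are the labels. There are two rows $0$ and $1$, adjacent
to all columns. For each condition $\pi$ of the form $ab\parallel a'b'$ there are
two more rows $0_\pi$ and $1_\pi$, adjacent to $a'$ and $b'$ only. Let $W$ be the
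set of all vertices.

Assign to the vertices the numbers $\epsilon_\nu=0,1,100,100^2,\dots$, starting
with the rows $0$ and $1$. Put $\delta_\nu=L+\epsilon_\nu$ for an integer
$L>100\max\epsilon_\nu$, and put $\delta(n)=\sum_\nu n_\nu\delta_\nu$ for
$n\in\Z^W$. Then
\begin{equation}\label{eq:unique}
  n,n'\in\N^W,\quad\textstyle\sum_\nu n_\nu<100,\quad\delta(n)=\delta(n')
  \qquad\Longrightarrow\qquad n=n'.
\end{equation}
Indeed, the degree determines first $\sum n_\nu$ and then the digits $n_\nu$.
We identify a subset of $W$, in particular an edge, with its indicator vector.

Let $\Sigma$ be the sum of the following terms:
\begin{enumerate}
\item[(T1)] $\point(2\delta(e))$ for each edge $e$;
\item[(T2)] $\point(\delta(e))$ for the edges $e=0O,\ 1O,\ 0A,\ 0B$;
\item[(T3)] $H(\delta(1A))$, $H(\delta(1B))$, and $H(\delta(1A)+\delta(1B))$;
\item[(T4)] $\point(2\delta(U))$ for $U=\{0,1,a,b\}$, for each condition $a=b$, and
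for $U=\{0,0_\pi,a',b'\}$ and $U=\{1,1_\pi,a',b'\}$, for each condition $\pi$;
\item[(T5)] $\lin(2\delta(U))$ for $U=\{0,1,a,b,0_\pi,1_\pi,a',b'\}$, for each
condition $\pi$.
\end{enumerate}
With $U_0=\{0,1,O,A\}$, we define
\[
  \Psi(H)\ =\ 3\,\Sigma+H(2\delta(U_0))-3 .
\]
Let $J$ be the largest argument of $H$ in these terms, and let $r=|W|+1$.

\begin{proof}[Proof of Theorem \ref{thm:cones}]
(a) Suppose that $\Psi(H)<0$ for a graded cone with lattice $\Lambda$. By Lemma
\ref{lem:tests}, all terms of $\Sigma$ vanish and $H(2\delta(U_0))\le2$. By (T1),
for each edge $e$ the cone has a unique lattice point $p_e$ of degree
$2\delta(e)$. Put $q_a=p_{1a}-p_{0a}$.

A $4$-cycle $U=\{\rho,\rho',a,b\}$ gives two points $p_{\rho a}+p_{\rho'b}$ and
$p_{\rho b}+p_{\rho'a}$ of degree $2\delta(U)$. For the rows $0,1$ they differ by
$\pm(q_a-q_b)$. So (T4) implies the conditions $a=b$. It also implies
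\[
  p_{0_\pi a'}-p_{0_\pi b'}=p_{0a'}-p_{0b'},\qquad
  p_{1_\pi a'}-p_{1_\pi b'}=p_{1a'}-p_{1b'}.
\]
Hence the two points given by $\{0_\pi,1_\pi,a',b'\}$ differ by
$\pm(q_{a'}-q_{b'})$. For $U$ as in (T5), the points of degree $2\delta(U)$
therefore include a translate of $\{0,q_a-q_b\}+\{0,q_{a'}-q_{b'}\}$. They are
collinear, so $ab\parallel a'b'$.

By (T2) and uniqueness, $p_{0O},p_{1O},p_{0A},p_{0B}$ lie in $2\Lambda$. Thus
$e_1\equiv p_{1A}$ and $e_2\equiv p_{1B}$ modulo $2\Lambda$. By (T3), none of
$p_{1A}$, $p_{1B}$, $p_{1A}+p_{1B}$ lies in $2\Lambda$. So $e_1,e_2$ are
independent modulo $2$, and hence linearly independent. Finally, the cone
contains a lattice segment in degree $2\delta(U_0)$ whose ends differ by $e_1$.
Since $H(2\delta(U_0))\le2$, the vector $e_1$ is primitive. By Lemma
\ref{lem:staudt}, the system has a solution.

(b) Take a configuration in $\Z^2$ as in Lemma \ref{lem:staudt}. Let $\Lambda$
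consist of the pairs $(n,x)\in\Z^W\times\Z^2$ such that $n$ has the same sum over
the rows as over the columns, and grade it by $\delta(n)$. This map is onto
because $\delta_1-\delta_0=1$. For an edge $e=\rho a$, put $x_e=q_a$ if $\rho$ is
$1$ or some $1_\pi$, and $x_e=0$ otherwise. Let $\Gamma$ be spanned by the points
$(2e,x_e)$. The edges span the hyperplane of all admissible $n$, and the
$4$-cycles $\{0,1,O,A\}$ and $\{0,1,O,B\}$ supply the two directions of $\Z^2$. So
$\Gamma$ has type $(r,J)$.

By \eqref{eq:unique}, for each $n$ that occurs in $\Psi$ the value $H(\delta(n))$
is the number of points of $\Z^2$ in the fiber
\[
  \Gamma_n\ =\ \Big\{\sum_e\lambda_ex_e:\ \lambda_e\ge0,\
  \sum_e2\lambda_e\,e=n\Big\}.
\]
Note that $\Gamma_{kn}=k\Gamma_n$. In (T1) the fiber is $\{x_e\}$, and in (T2) it
is $\{0\}$. In (T3) the fibers are the points $(\frac12,0)$, $(0,\frac12)$, and
$(\frac12,\frac12)$. In (T4) the fiber is the segment between the sums over the
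two perfect matchings of $U$, and these sums are equal. In (T5) the rows
$0_\pi,1_\pi$ use up the columns $a',b'$. So the fiber is
$[q_a,q_b]+[q_{a'},q_{b'}]$, which is a lattice segment or a lattice point.
Therefore $\Sigma=0$. The fiber over $2U_0$ is $[q_O,q_A]$, which has two lattice
points, and so $\Psi(H)=-1$.
\end{proof}

\section{A special family of polytopes}\label{sec:family}

We now write down the inequalities of Theorem \ref{thm:transfer} and prove part
(b). For a lattice $d$-polytope $P$, put $D=d+1$ and $V=\sum a_i$. Let $C_P$ be
the cone over $P\times\{1\}$, graded by the last coordinate $\deg$, and identify
$P$ with $P\times\{1\}$. The following is standard.

\begin{lemma}\label{lem:cosets}
Let $\Lambda_0\subset\Z^D$ be a sublattice of index $n$ that contains the
vertices of $P$. For each coset $\gamma$ of $\Lambda_0$,
\[
  \sum_{x\in C_P\cap\gamma}t^{\deg x}\ =\ \frac{a^\gamma(t)}{(1-t)^D},
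\]
where $a^\gamma$ has nonnegative integer coefficients, $a^\gamma(1)=V/n$, and
$\sum_\gamma a^\gamma(t)=\sum_ia_it^i$. The smallest exponent of $a^\gamma$ is the
least degree of a point of $C_P\cap\gamma$. The largest is $D$ minus the least
degree of an interior point of $C_P$ in $-\gamma$.
\end{lemma}

\begin{proof}
Triangulate $P$ without new vertices. One can remove facets from the resulting
simplicial cones so that they partition $C_P$, and so that removing the
complementary facets partitions the interior of $C_P$ \cite[Chapter 5]{BS}. Then
$a^\gamma$ counts, by degree, the points of $\gamma$ in the half-open fundamental
parallelepipeds. The lattice points of each parallelepiped are equally divided
among the cosets. Subtracting a point from the sum of the $D$ generators maps a
parallelepiped onto the complementary one, which gives the last claim.
\end{proof}

Fix $r$, $J$, and $\Psi$, and put $\ell=(J+1)!$ and $v=2r+1$. Our inequalities
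depend on four positive integers $y,w,K,M$. We require $y\ge2\ell$. Let $\omega$
be the number of primes $p\le y$, let $Q$ be their product, and put
\[
  N=\ell Q,\qquad\kappa=v\omega+r.
\]
The prime divisors of $N$ are exactly the primes $p\le y$. We also require
$w>4N\kappa$. The dimension is given by
\[
  D\ =\ d+1\ =\ Nw+2v\omega+r-1 .
\]
Note that $D-2r\ge Nw$.

For $0\le j<N$, let $\nu(j)$ be the number of primes $p\le y$ that do not divide
$j$. Define the \emph{windows}
\[
  I_j=\{\mu_j,\ \mu_j+1,\ \dots,\ \mu_j+r\},\qquad\text{where }\mu_j=jw+v\,\nu(j).
\]
An index in no window is called \emph{stray}. Consecutive windows are separated
by stray indices. We have $I_0=\{0,\dots,r\}$, and $\mu_{iQ}=iQw$ for
$0\le i\le J$. Put
\[
  m_j=\sum_{i\in I_j}a_i,\qquad u=\sum_{\gcd(j,N)=1}m_j,\qquad
  f=\sum_{i\text{ stray}}a_i .
\]
With Euler's function $\varphi$, define the linear forms
\begin{align*}
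  \Phi_1&\ =\ V-Nm_{N-1}+K\big(u-\varphi(N)\,m_{N-1}\big),\\
  \Phi&\ =\ V-Nm_0+N\Phi_1+Mf .
\end{align*}
The sequence in Theorem \ref{thm:transfer} consists of the inequalities
\begin{equation}\label{eq:ineq}
  M\Phi+\psi_0a_0+\sum_{i=1}^J\psi_i\,a_{iQw}\ \ge\ 0,
\end{equation}
one for each admissible choice of $y,w,K,M$.

\begin{proof}[Proof of Theorem \ref{thm:transfer}(b)]
Let $(\Gamma,\Lambda,\delta)$ have type $(r,J)$. We construct a lattice
$d$-polytope for which the left side of \eqref{eq:ineq} equals $\Psi(H)$.

Put $b=Nw-1+2v\omega$, so that $D=b+r$. On $\R^b\times(\Lambda\otimes\R)$ define
$\deg(\xi,x)=\sum_i\xi_i+\delta(x)/\ell$. Let
$\Lambda_\ell=\{x\in\Lambda:\ell\mid\delta(x)\}$ and
$\Lambda_0=\Z^b\times\Lambda_\ell$. Choose $x_0\in\Lambda$ with $\delta(x_0)=1$, and
let $g=(\xi,x_0/Q)$. Here $\xi$ has $Nw-1$ coordinates equal to $1/N$, followed
by $v$ copies of the pair $(1/p,\,1-1/p)$ for each prime $p\le y$. Then $g$ has
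order $N$ modulo $\Lambda_0$, and $\deg g=w+v\omega$ is an integer.

Consider the cone $\R_{\ge0}^b\times\Gamma$ with the lattice $\Lambda_0+\Z g$.
Every positive integer up to $J$ divides $\ell$, so this cone is spanned by
points of $\Lambda_0$ of degree $1$. Hence it is the cone over a lattice
$d$-polytope $P$.

The coset $jg+\Lambda_0$, for $0\le j<N$, is a product. Its first factor
contributes
\[
  t^{\,j(Nw-1)/N+v\nu(j)}\big/(1-t)^b
\]
to the generating function. The points of the second factor
$\Gamma\cap(jx_0/Q+\Lambda_\ell)$ have degrees in $j/N+\N$. Decomposing $\Gamma$ into
half-open simplicial cones, we see that they contribute
$t^{j/N}\beta_j(t)/(1-t)^r$ with a polynomial $\beta_j$ of degree at most $r$. So
the numerator for this coset is $t^{\mu_j}\beta_j(t)$, and its exponents lie in
$I_j$.

By Lemma \ref{lem:cosets} we get $f=0$ and $m_j=V/N$ for all $j$. Thus $\Phi=0$.
For $1\le i\le J$, the coefficient $a_{iQw}=\beta_{iQ}(0)$ counts the points
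$x\in\Gamma\cap(ix_0+\Lambda_\ell)$ with $\delta(x)=i$, and so it equals $H(i)$.
\end{proof}

\section{Linear inequalities for the coefficients}\label{sec:valid}

To prove part (a) we must control all lattice $d$-polytopes. The first tool
says that a large enough drop in the $h^*$-vector comes from a sublattice. It
rests on the linear version of Kneser's theorem. For subspaces $A,B$ of a field,
let $AB$ denote the span of all products.

\begin{theorem}[Hou, Leung, and Xiang \cite{HLX}]\label{thm:HLX}
Let $E/F$ be a finite separable field extension, let $A,B\subset E$ be nonzero
$F$-subspaces, and let $S$ be the field $\{x\in E:xAB\subset AB\}$. Then
\[
  \dim_FAB\ \ge\ \dim_FA+\dim_FB-\dim_FS .
\]
\end{theorem}

\begin{lemma}\label{lem:gap}
Let $P$ be a lattice polytope and $k\ge1$. Let $\Lambda_0$ be the lattice generated
by the lattice points of $C_P$ of degree at most $k$. If
\[
  a_{k+1}+\dots+a_{2k}\ <\ \tfrac12\,(a_0+\dots+a_k),
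\]
then $a^{\Lambda_0}$ has degree at most $2k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cosets}, passing to the lattice $\Lambda_0$ preserves
$a_0,\dots,a_k$ and does not increase the other coefficients. So we may assume
that $\Lambda_0$ is the whole lattice.

The ring $R=\C[C_P\cap\Lambda_0]$ is a Cohen--Macaulay domain, by Hochster's
theorem, and it is integral over the subalgebra generated by $R_1$
\cite[Chapter 6]{BHz}. Hence it is free over a polynomial ring
$\C[\lambda_0,\dots,\lambda_d]$ with $\lambda_i\in R_1$, and a homogeneous basis has
$a_i$ elements of degree $i$. Let $E$ be the field of fractions of degree zero, and
let $F=\C(\lambda_1/\lambda_0,\dots,\lambda_d/\lambda_0)$. Dividing each basis element
by the appropriate power of $\lambda_0$ gives a basis of $E$ over $F$. So the
$F$-span $U_j$ of $R_j/\lambda_0^j$ has dimension $a_0+\dots+a_j$.

Put $U=U_k$. Then $1\in U$ and $U^2\subset U_{2k}$, so $\dim U^2<\frac32\dim U$.
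Let $S=\{x\in E:xU^2\subset U^2\}$. We have $(US)^2=U^2$, and Theorem
\ref{thm:HLX} gives $\dim U^2\ge2\dim US-\dim S$. If $US\ne S$, then
$\dim US\ge2\dim S$, and hence $\dim U^2\ge\frac32\dim US\ge\frac32\dim U$. This is a
contradiction. So $US=S$, and $U^2=S$ is a field.

This field contains $F$ and all the quotients $\mathbf t^x/\lambda_0^{\deg x}$,
where $\mathbf t^x$ is a monomial of $R$ of degree at most $k$. These exponents
$x$ generate the lattice, so $U^2=E$. Hence $U_{2k}=E$, which means that $a_i=0$
for $i>2k$.
\end{proof}

The second tool bounds the weight of the last window. We postpone its proof to
Section \ref{sec:last}.

\begin{proposition}\label{prop:top}
For every sufficiently large $y$ there is a positive integer $K$ with the
following property. For every $\eta>0$ and every sufficiently large $w$ there is a
constant $M_1$ such that
\[
  \Phi_1\ \ge\ -\eta V-M_1f\qquad\text{for every lattice $d$-polytope.}
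\]
\end{proposition}

Fix $y$, $K$, $w$, and $M_1$ as in the proposition, with $\eta=1/(2N(N+1))$.

\begin{proposition}\label{prop:dichotomy}
There is a constant $C$ such that for all sufficiently large $M$, every lattice
$d$-polytope satisfies one of the following:
\begin{enumerate}
\item[\upshape(i)] $\Phi\ge V/(2N+2)$;
\item[\upshape(ii)] $\Phi\ge f$, and there is a graded cone whose Hilbert function
satisfies $|H(i)-a_{iQw}|\le Cf$ for $1\le i\le J$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $m_{N-1}=0$, then $\Phi_1\ge V$ and hence $\Phi\ge V$. So assume $m_{N-1}>0$. For
large $M$, Proposition \ref{prop:top} gives
\begin{equation}\label{eq:coarse}
  \Phi\ \ge\ V-Nm_0-\frac V{2N+2}+2Nf .
\end{equation}
If $f\ge m_0/2$, then (i) follows. So assume $f<m_0/2$ as well.

The indices $r+1,\dots,2r$ are stray, so Lemma \ref{lem:gap} applies with $k=r$.
Let $n$ be the index of the resulting lattice $\Lambda_0$. By Lemma
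\ref{lem:cosets},
\begin{equation}\label{eq:interior}
  \deg x\ \ge\ D-2r\ \ge\ Nw\qquad
  \text{for every $x\in\Lambda_0$ in the interior of $C_P$.}
\end{equation}
Since $m_{N-1}>0$, the same lemma, applied to $\Z^D$, gives an interior lattice
point $z$ with
\[
  \deg z\ \le\ D-\mu_{N-1}\ <\ w+\kappa .
\]
We have $(N-1)(w+\kappa)<Nw$. So by \eqref{eq:interior} the order of $z$ modulo
$\Lambda_0$ is at least $N$, and in particular $n\ge N$. All lattice points of $C_P$
of degree at most $r$ lie in $\Lambda_0$, so $m_0\le V/n$. If $n>N$, then (i) follows
from \eqref{eq:coarse}.

It remains to treat $n=N$. The cosets are then $jz+\Lambda_0$ for $0\le j<N$; let
$a^{(j)}$ be their numerators. If $x\in C_P$ lies in the $j$-th coset, then
\eqref{eq:interior} applies to $x+(N-j)z$ and gives $\deg x\ge jw-N\kappa$. If $x$ is
an interior point in the opposite coset, then it applies to $x+jz$ and gives
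\[
  D-\deg x\ \le\ 2r+j(w+\kappa)\ \le\ jw+2N\kappa .
\]
By Lemma \ref{lem:cosets}, the exponents of $a^{(j)}$ lie in the interval
$[jw-2N\kappa,\ jw+2N\kappa]$. These intervals are disjoint, and the $j$-th one
contains $I_j$. Hence $m_j=V/N-f_j$, where $f_j\ge0$ is the sum of the stray
coefficients of $a^{(j)}$, and $\sum f_j=f$. It follows that $V-Nm_0\ge0$ and
$\Phi_1\ge-Kf$. So $\Phi\ge f$ once $M>NK$.

Finally, consider the sublattice
\[
  \Lambda'\ =\ \{x\in\Z^D:\ \deg x=iQw\text{ and }x\in iQz+\Lambda_0
  \text{ for some }i\in\Z\}.
\]
It has finite index. With the degree $\delta(x)=i$, it makes $C_P$ a graded cone.
For $1\le i\le J$ and $j=iQ$ we have $\mu_j=iQw$, and so
\[
  H(i)\ =\ \sum_{e\le\mu_j}a^{(j)}_e\binom{\mu_j-e+d}{d}.
\]
The term with $e=\mu_j$ is $a_{iQw}$. All other nonzero terms have stray indices
$e$. This proves (ii), with $C=\binom{2d}{d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(a)]
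We claim that \eqref{eq:ineq} is valid for large $M$. In case (i) of Proposition
\ref{prop:dichotomy}, its left side is at least
\[
  \frac{MV}{2N+2}-V\max_i|\psi_i| .
\]
In case (ii) it is at least $Mf+\Psi(H)-Cf\sum_i|\psi_i|$, and $\Psi(H)\ge0$ by
hypothesis. Both bounds are nonnegative for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:cones} and \ref{thm:transfer}, from a Diophantine system we
can compute a sequence of inequalities which contains a valid one if and only if
the system has no integer solution. If the valid inequalities were recursively
enumerable, then so would be the systems without a solution. The systems with a
solution are recursively enumerable too, so solvability would be decidable. This
contradicts the theorem of Davis, Putnam, Robinson, and Matiyasevich
\cite{matiyasevich}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
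A decidable set is recursively enumerable, and validity in dimension $d$ is the
conjunction of validity in the degrees $s=0,\dots,d$. This proves (a).

An invalid inequality is refuted by a finite computation. So if ZFC is consistent,
the inequalities that it proves are valid. They form a recursively enumerable set,
and (b) follows.

By \cite{LZ}, a lattice $d$-polytope of normalized volume at most $V$ is
unimodularly equivalent to one in a cube of side $dV$. A computable bound on the
volume of a smallest counterexample would therefore decide validity. This proves
(c).
\end{proof}

\section{The last window}\label{sec:last}

It remains to prove Proposition \ref{prop:top}. This is where the shifts $v\nu(j)$
and the choice of $N$ are used. Let $\theta(\xi)=\max(2/N-\xi,\,0)$, and put
\[
  \Theta(n)\ =\ \frac1{\varphi(n)}\sum_{\substack{1\le k\le n\\ \gcd(k,n)=1}}
  \theta(k/n).
\]
Thus $\Theta(N)=1/(N\varphi(N))$. We need the following fact, which we prove at the
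end of the section.

\begin{lemma}\label{lem:sieve}
If $y$ is sufficiently large, then there is a $\gamma>0$ such that
$\Theta(n)\le\Theta(N)-\gamma$ for all $n\ne N$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:top}]
Decrease $\gamma$ so that $K=2/(\gamma\varphi(N))$ is an integer. Neither $\gamma$
nor $K$ depends on $w$.

\smallskip\noindent\emph{Simplices.}
Let $P$ be a simplex. The lattice points of the fundamental parallelepiped of
$C_P$, written in the basis of vertices as $g=(g_1,\dots,g_D)\in[0,1)^D$, form a
subgroup $G$ of $(\R/\Z)^D$ of order $V$. The coefficient $a_i$ is the number of
$g\in G$ with $\age(g):=\sum_kg_k=i$. The sum $\age(g)+\age(-g)$ is the number of
nonzero coordinates of $g$. Call two elements \emph{conjugate} if they generate
the same subgroup. This sum, and the order of each coordinate, are constant on
each class of conjugates.

Let $T$ be the set of $g$ with $\age(g)\in I_{N-1}$ and $\age(-g)\in I_1$. We first
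show that
\begin{equation}\label{eq:T}
  m_{N-1}-3f\ \le\ |T| .
\end{equation}
If $\age(g)\in I_{N-1}$, then $\age(-g)<w+\kappa$. So $\age(-g)$ is stray, or lies in
$I_0$, or lies in $I_1$. The first case occurs at most $f$ times. If $f\ge m_0/2$,
the second occurs at most $2f$ times. If $f<m_0/2$, it does not occur: by Lemma
\ref{lem:gap}, $\age(-g)\le r$ would imply $\age(g)\le2r$. This proves
\eqref{eq:T}.

Let $Z$ be the set of all conjugates of elements of $T$. For $g\in Z$,
\[
  Nw+2v\omega\ =\ \mu_1+\mu_{N-1}\ \le\ \age(g)+\age(-g)\ \le\ D .
\]
Suppose that $\age(g)\in I_j$ and $\age(-g)\in I_{j'}$. The upper bound gives
$j+j'\le N$. The lower bound then gives $v\,(2\omega-\nu(j)-\nu(j'))\le2r$. Since
$v>2r$, we get $\nu(j)=\omega$, that is, $\gcd(j,N)=1$. Therefore
\begin{equation}\label{eq:Z}
  |Z|\ \le\ u+2f .
\end{equation}

For $g\in G$, let $\bar\theta(g)$ be the average of $\theta(1-g_k)$ over the $D$
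coordinates. Let $\beta(g)$ be the fraction of coordinates whose order in $\R/\Z$ is
not $N$, and put $B=\sum_{g\in Z}\beta(g)$. If $g_k$ has order $n$, then the average
of $\theta(1-g_k)$ over the conjugates of $g$ is $\Theta(n)$. So Lemma
\ref{lem:sieve} gives
\[
  \sum_{g\in Z}\bar\theta(g)\ \le\ \Theta(N)\,|Z|-\gamma B .
\]
Put $\varepsilon=\kappa/(Nw)$. For $g\in T$, the average of the numbers $1-g_k$ is at
most $(w+\kappa)/D\le1/N+\varepsilon$, and hence
\begin{equation}\label{eq:theta}
  \bar\theta(g)\ \ge\ 1/N-\varepsilon .
\end{equation}
Combining the last two inequalities with \eqref{eq:T} and \eqref{eq:Z}, we obtain
\begin{equation}\label{eq:B}
  \gamma B\ \le\ \frac{u-\varphi(N)\,m_{N-1}}{N\varphi(N)}+\varepsilon V+5f .
\end{equation}

Now let $\rho(g)$ be the fraction of coordinates with $g_k=1-1/N$. A coordinate of
order $N$ has $\theta(1-g_k)=1/N$ if it takes this value, and $\theta(1-g_k)=0$
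otherwise. Every coordinate has $\theta(1-g_k)\le2/N$. So \eqref{eq:theta} implies
\[
  \rho(g)\ \ge\ 1-N\varepsilon-2\beta(g)\qquad\text{for }g\in T .
\]
For fixed $k$, the elements with $g_k=1-1/N$, if there are any, form a coset of a
subgroup of index at least $N$. Hence $\sum_{g\in G}\rho(g)\le V/N$, and so
$|T|\le V/N+N\varepsilon V+2B$. Together with \eqref{eq:T} and \eqref{eq:B}, this
gives
\[
  \Phi_1\ \ge\ -\Big(N^2+\frac{2N}\gamma\Big)\varepsilon V
  -\Big(3N+\frac{10N}\gamma\Big)f .
\]
As $\varepsilon\to0$ for $w\to\infty$, for large $w$ every simplex satisfies
\begin{equation}\label{eq:simplex}
  \Phi_1\ \ge\ -\tfrac\eta2\,V-M_0f,\qquad M_0=3N+10N/\gamma .
\end{equation}

\smallskip\noindent\emph{Polytopes.}
Fix such a $w$, and let $P$ be arbitrary. The coefficients of $\Phi_1$, as a linear
form in the $a_i$, are constant on each window. Let $C_1$ bound their absolute
values.

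There is a lattice $d$-polytope $P'\subset P$, with a number of vertices bounded
independently of $P$, whose normalized volume satisfies $V-V'\le\eta V/(2C_1)$.
To see this, apply an affine map so that $P$ lies between concentric balls of
radii $1$ and $d$, and take the convex hull of a sufficiently fine net in its
vertex set. By Stanley's monotonicity theorem \cite{stanley93}, the coefficients of
$P'$ satisfy $0\le a_i'\le a_i$. So $f(P')\le f$ and
\begin{equation}\label{eq:approx}
  \Phi_1(P)\ \ge\ \Phi_1(P')-\tfrac\eta2\,V .
\end{equation}

Triangulate $P'$ without new vertices. The number of $d$-simplices is at most a
constant $S$ that does not depend on $P$. The formula of Betke and McMullen
\cite{BM} reads
\[
  \sum_ia_i'\,t^i\ =\ \sum_F\sum_gt^{\deg g}\,h_F(t).
\]
Here $F$ runs over the faces of the triangulation, including the empty face, $g$
runs over the lattice points in the open parallelepiped spanned by the vertices of
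$F$, and $h_F$ is the $h$-polynomial of the link of $F$. The number $h_F(1)\le S$
counts the $d$-simplices containing $F$. So if we replace $h_F(t)$ by $h_F(1)$, we
get the sum of the $h^*$-polynomials of all $d$-simplices $\sigma$ of the
triangulation.

The link is a ball or a sphere. Its $h$-vector is thus the Hilbert function of a
standard graded algebra \cite[Chapter 5]{BHz}, and the exponents of $h_F$ form an
interval starting at $0$. Consequently, either all exponents of $t^{\deg g}h_F(t)$
lie in one window, or $g$ contributes at least $1$ to $f(P')$. Points $g$ of the
first kind contribute equally to $\Phi_1(P')$ and to $\sum_\sigma\Phi_1(\sigma)$, and
there are at most $f$ points of the second kind. Hence
\[
  \Phi_1(P')\ \ge\ \sum_\sigma\Phi_1(\sigma)-2C_1Sf,\qquad
  \sum_\sigma f(\sigma)\ \le\ Sf .
\]
With \eqref{eq:simplex} and \eqref{eq:approx}, this proves the proposition for
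$M_1=(M_0+2C_1)S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sieve}]
Put $x=2n/N$ and $R=Q/\varphi(Q)$. Then
\[
  N^2\,\Theta(n)\ =\ \frac n{\varphi(n)}\cdot\frac4{x^2}
  \sum_{\substack{1\le k<x\\ \gcd(k,n)=1}}(x-k),
  \qquad\qquad N^2\,\Theta(N)=R .
\]

First let $2n\le yQ$. There are finitely many such $n$, so it suffices to show
$N^2\Theta(n)<R$ for $n\ne N$. A positive integer $m\le yQ$ has at most $\omega$
distinct prime factors. So $m/\varphi(m)\le R$, with equality only if $Q\mid m$.

If $n$ is odd, this gives $n/\varphi(n)\le R/2$ (take $m=2n$), while the sum is less
than $x^2/2$. If $n$ is even, only odd $k$ occur. If there are $h$ odd positive
integers below $x$, then the sum is at most $hx-h^2\le x^2/4$. So
$N^2\Theta(n)\le R$. Equality requires that $Q\mid n$, that $x=2h$, and that every
odd $k<x$ be prime to $n$. Since $3\mid Q$, this forces $x=2$, that is, $n=N$.

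Now let $2n>yQ$, so that $x>y/\ell\ge2$. By Brun's sieve \cite[Theorem 2.2]{HR},
there is an absolute constant $C_2$ such that the number of positive integers
$k\le x$ prime to $n$ is at most $C_2\,x\prod_{p\mid n,\ p\le x}(1-1/p)$. Hence
\[
  N^2\,\Theta(n)\ \le\ 4C_2\prod_{p\mid n,\ p>x}(1-1/p)^{-1}.
\]
Since $Q\le4^y$, the number of prime factors of $n$ is at most
$\log_2(x\ell)+2y\le3\ell x$. Each factor of the product is at most $e^{2/x}$, so
$N^2\Theta(n)\le4C_2e^{6\ell}$. This bound does not depend on $y$, whereas
$R\to\infty$ as $y\to\infty$. So it is at most $R-1$ for large $y$.
\end{proof}

In our construction the dimension grows with the size of the Diophantine system.
This leaves the following question.

\medskip
{\bf Problem.} \emph{Is there a single dimension $d$ in which the validity of linear
inequalities for Ehrhart coefficients is undecidable?}

\end{document}
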